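\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbf H}
\newcommand{\BR}{\mathbf R}
\newcommand{\BC}{\mathbf C}
\newcommand{\BZ}{\mathbf Z}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Counting minimal surfaces in $\BH^4$]{Counting solutions of every genus to the asymptotic Plateau problem in $\BH^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic link in the sphere at infinity of $\BH^4$ bounds finitely many oriented minimal surfaces of each Euler characteristic, and we count them. If each surface is given the sign of its Morse index, and each of its double points a universal weight, then the generating function of all the surfaces is the HOMFLYPT polynomial of the link, after an explicit change of variables. This constructs and computes, in all genera, a corrected form of the link invariants proposed by Fine. As an application, a generic trefoil bounds minimal surfaces of arbitrarily large genus, and so does a generic representative of any knot whose chirality is detected by the HOMFLYPT polynomial.
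\end{abstract}

\maketitle

\section{Introduction}

The asymptotic Plateau problem asks for the minimal submanifolds of hyperbolic space which have a prescribed boundary at infinity. Anderson showed that an area minimizing solution always exists \cite{A1}. Much less is known about how many solutions there are. Coskunuzer proved that a generic Jordan curve at infinity of $\BH^3$ bounds a single area minimizing surface, and that some curves bound several \cite{Co}. Without the minimizing hypothesis there can be uncountably many solutions \cite{HLS}. Alexakis and Mazzeo \cite{AM}, following Tomi--Tromba \cite{TT} and White \cite{W1}, counted the embedded solutions in $\BH^3$ with signs. For a smooth Jordan curve the answer is always $1$ for disks and $0$ in higher genus.

In $\BH^4$ the boundary can be knotted. Fine proved that a signed count of minimal \emph{disks} is then a knot invariant \cite{F}. He proposed that counting minimal surfaces of every topological type should give link invariants. By analogy with the work of Ekholm and Shende \cite{ES}, he suggested that these should be related to the coefficients of the HOMFLYPT polynomial. Numerical evidence for disks is given in \cite{SU}. Beyond disks, both the finiteness and the invariance of the count were left open, because necks can pinch off.

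In this paper, we solve this counting problem for all links and all genera. Let $P_L(a,z)$ be the HOMFLYPT polynomial \cite{H}, normalized by $P_{\rm unknot}=1$ and $a^{-1}P_{L_+}-aP_{L_-}=zP_{L_0}$. For an immersed minimal surface $\Sigma$ with transverse double points, let $\ind\Sigma$ be its Morse index, $N(\Sigma)$ the number of its double points, and $\delta(\Sigma)$ their number counted with signs. Put
\begin{equation}\label{Z}
Z_L(a,z)=\sum_\Sigma\,(-1)^{\ind\Sigma}\;a^{2\delta(\Sigma)}\;z^{-\chi(\Sigma)}\;(1-z^2)^{N(\Sigma)} .
\end{equation}
The sum runs over all oriented minimal surfaces, connected or not, bounded by the oriented link $L$. The main result is the following. The nondegeneracy condition in it, regularity, is given in Definition 2.3.

\medskip
\noindent\textbf{Theorem 6.2.} The regular links form a residual subset of the space of smooth oriented links in $S^3_\infty=\partial_\infty\BH^4$. A regular link $L$ bounds finitely many minimal surfaces of each Euler characteristic, and
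$$Z_L(a,z)=z^{-1}\,P_L\big(a,(a^{-1}-a)z\big).$$

\medskip
Thus $Z_L$ is a link invariant, and the minimal surfaces bounded by $L$ determine its whole HOMFLYPT polynomial. The formula corrects the proposed picture in two ways: every double point carries the weight $1-z^2$, and the second variable of $P_L$ is rescaled. The same formula holds for the classical Plateau problem in a geodesic ball (Theorem 5.3).

Since $N\geq|\delta|$, the weight forces most knots to bound infinitely many solutions.

\medskip
\noindent\textbf{Corollary 6.3.} Let $K\subset S^3_\infty$ be a regular knot. Unless $P_K$ is a polynomial in the single expression $(a^{-1}-a)^2-z^2$, the knot $K$ bounds minimal surfaces of arbitrarily large genus. This applies whenever $P_K(a,z)\neq P_K(a^{-1},z)$, for example to every nontrivial torus knot.

\medskip
Here is an outline of the method. We first work in a large ball, and regard $\BH^4$ as a subspace of $\BH^6$. In $\BH^6$, the minimal surfaces over a generic path of links are embedded. So nothing pinches, and White's degree theory applies. When a link is pushed off $\BH^4$, each double point of each surface can either come apart or open into a catenoidal neck. We show that the necks count $-1$, which explains the weight $1-z^2$. To keep track of $\delta$, we show that in a generic one-parameter family in $\BH^4$ topology is lost only at nontransverse double points, and that this does not change $\delta$. Hence $Z_L$ is an invariant.

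To compute it, we let two oppositely oriented strands of the link bound a thin band. A minimal surface either contains the whole band, or leaves the two strands in two separate sheets. The surfaces of the first kind correspond to the surfaces bounded by the link with the band cut. For the second kind, a full twist of the band multiplies the count by $a^2$. Together, these two facts give the skein relation. (Fine has suggested in lectures that a skein relation should arise from pushing two strands through each other.) Finally, we let the radius of the ball tend to infinity.

The paper is organized as follows. Section 2 contains the definitions and the background. In Section 3, we study how minimal surfaces degenerate at a double point. We prove invariance in Section 4, and the skein relation in Section 5. In Section 6, we pass to the sphere at infinity. Section 7 contains some concluding remarks.

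\section{Preliminaries}

Let $r$ be the distance from a fixed origin in $\BH^4\subset\BH^6$, and let $S^3_R\subset S^5_R$ be the spheres of radius $R$. Links are smooth and oriented, and lie in $S^3_R$ unless we say otherwise. We write $A$ for the second fundamental form, and $u\cdot v$ for the complex bilinear product.

\begin{defn}[Compact Case]
Let $R<\infty$, and let $\Gamma\subset S_R^{n-1}$ be a link, possibly only immersed. A \emph{minimal surface bounded by} $\Gamma$ is a smooth conformal harmonic map $X$ into $\BH^n$ whose boundary values parametrize $\Gamma$ with its orientation. The domain is a compact bordered Riemann surface without closed components, and $X$ is taken up to reparametrization.
\end{defn}

Such a surface $\Sigma$ lies in the convex hull of $\Gamma$. By the Hopf lemma, it meets the sphere only along its boundary, and transversally. So its branch points are interior. As $\Delta r\geq1$, its area is at most the length of $\Gamma$. The Gauss--Bonnet formula bounds $\int|A|^2$ in terms of $\chi(\Sigma)$ and the total curvature of $\Gamma$.

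If $n=4$, $\Sigma$ is immersed and $v$ is a framing of $\Gamma$, let $e(\Sigma,v)$ be the Euler number of the normal bundle relative to $v$. If $\Gamma=L$ is embedded, intersecting $\Sigma$ with a push-off gives
\begin{equation}\label{euler}
2\delta(\Sigma)=\lk(L,L^v)-e(\Sigma,v).
\end{equation}
We use this to define $\delta$ when the double points are not transverse.

\begin{defn}[Noncompact Case]
We also allow minimal surfaces of finite topological type with ends of one of two kinds. Each comes with a positive length scale $\rho$.

(i) A surface bounded by $L\subset S^3_\infty$ is, outside a compact set, a normal graph over the geodesic cone on $L$. Here $\rho=1$.

(ii) A curve in $S^3_R$, $R<\infty$, may have \emph{cusps}. In local coordinates, a cusp bounds the region $\{x>0,\ 0\leq y_1\leq f(x),\ y_2=0\}$, where $f$ is smooth, positive for $x>0$ and zero for $x\le0$. The surface is a normal graph over this region near the cusp, and $\rho=f$ there.

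The \emph{norm} of a normal section $u$ is the $C^{2,1/2}$ norm of $u/\rho$ in the metric $\rho^{-2}g$. In both cases we require the local norm of the graph to tend to $0$ along the end.
\end{defn}

Condition (i) holds when the closure of the surface is $C^1$ and orthogonal to $S^3_\infty$, as for the surfaces in \cite{F}. An immersed surface is \emph{nondegenerate} if it has no Jacobi field $u\neq0$ which vanishes on the boundary and has $u/\rho$ bounded. Its index is the supremum of the indices of its compact subdomains.

\begin{defn}
The \emph{null vector} of a plane with oriented orthonormal basis $e_1,e_2$ is $e_1-ie_2$, up to scale. Two planes form a \emph{complex pair} if their null vectors $\alpha,\beta$ satisfy $\alpha\cdot\beta=0$. A curve in $S^3_R$, $R\leq\infty$, is \emph{regular} if every minimal surface it bounds is immersed and nondegenerate, and has no self-intersections other than transverse double points whose tangent planes do not form a complex pair.
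\end{defn}

Now, we recall the compactness theory. There is $\eta>0$ such that $\int_{\Sigma\cap B_s}|A|^2\leq\eta$ implies $|A|\leq C/s$ in $B_{s/2}$, both in the interior and up to a single smooth boundary arc (see \cite{A2}, \cite{W4}). A \emph{concentration point} of a sequence is a point where the limit of the measures $|A|^2\,dA$ has an atom of mass at least $\eta$. By Allard's theorems \cite{Al1}, \cite{Al2}, the convergence is smooth wherever the limit varifold has density $1$, or density $1/2$ at a smooth boundary arc.

\begin{lem}\label{compact}
Let $\Gamma_i\to\Gamma$ be embedded links in $S_R^{n-1}$, $R<\infty$, and let $\Sigma_i$ be immersed minimal surfaces bounded by $\Gamma_i$ with $\chi(\Sigma_i)\geq\chi$. Then a subsequence converges as varifolds to a minimal surface $\Sigma$ bounded by $\Gamma$ with $\chi(\Sigma)\geq\chi$. The convergence is smooth away from finitely many interior points, at which $\Sigma$ has density at least $2$.
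\end{lem}

\begin{proof}
Away from the concentration points, a subsequence converges smoothly as immersions. Near such a point $x$, the limit has finite total curvature and bounded area ratios. So it consists of punctured disks, and of one punctured half-disk if $x\in\Gamma$. The punctures are removable (see \cite{W4}, and \cite{HH} for the boundary). If $x$ is on the sphere, the maximum principle excludes the disks, and the half-disk is unbranched. The density is then $1/2$, so $x$ is not a concentration point. Finally, a piece of $\Sigma_i$ with $k$ boundary circles has Euler characteristic at most $k$, and it is replaced in the limit by $k$ disks.
\end{proof}

\begin{lem}[\cite{W1}, \cite{W2}]\label{white}
Let $\Gamma_s$, $0\leq s\leq1$, be a path of links in $\BH^n$. Let $\mathcal M$ be a set of pairs $(s,\Sigma)$, with $\Sigma$ a compact immersed minimal surface bounded by $\Gamma_s$, which is open and compact in the smooth topology. If the surfaces over $s=0$ and $s=1$ are nondegenerate, then $\sum(-1)^{\ind\Sigma}$ is the same over these two values.
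\end{lem}

The next lemma treats the two kinds of ends together. For cusps, it is a form of the bridge principle \cite{W3}.

\begin{lem}\label{persist}
Let $\Sigma$ be an immersed nondegenerate surface as in Definition 2.2. Let $\Sigma_i'$ be compact surfaces with length scales $\rho_i$, converging smoothly to $(\Sigma,\rho)$ on compact subsets of $\Sigma$. Suppose that, at any sequence of points leaving all such subsets, $|\nabla\rho_i|\to0$ and the surfaces rescaled by $\rho_i^{-1}$ subconverge smoothly to a totally geodesic plane or horodisk in $\BH^4$, or to a flat strip or capped half-strip in $\BR^4$.

Then there is $c>0$ such that, for large $i$, exactly one normal graph over $\Sigma_i'$ with the same boundary and with norm at most $c$ is minimal. Its norm tends to $0$, it is nondegenerate, and it has the index of $\Sigma$.
\end{lem}

\begin{proof}
Let $J_i$ be the Jacobi operator of $\Sigma'_i$. We claim that $\|u\|\leq C\|\rho_iJ_iu\|_{C^{0,1/2}}$ for $u$ vanishing on the boundary. If not, the Schauder estimates give $u_i$ with $\max|u_i|/\rho_i=1$ and $\rho_iJ_iu_i\to0$. Rescale at a maximum point. The limit is either a Jacobi field on $\Sigma$ with $u/\rho$ bounded, or a bounded solution of $\Delta u=2u$ or $\Delta u=0$ on one of the models, with zero boundary values. It is nonzero, which is impossible in each case. The scaled mean curvature of $\Sigma_i'$ tends to $0$, so the inverse function theorem gives the graph and its uniqueness.

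Outside a fixed compact subset of $\Sigma$, the second variation is at least $c'\int\rho_i^{-2}|u|^2$, uniformly in $i$. Hence the eigensections of $\rho_i^2J_i$ with eigenvalue below $c'/2$ decay exponentially there, and these eigenvalues converge to those of $\Sigma$. The same holds for the minimal graphs. Since $0$ is not an eigenvalue of $\Sigma$, the indices agree.
\end{proof}

\begin{rmk}
Call this graph the \emph{continuation} of $\Sigma$. Let $\mathcal S$ be a set of nondegenerate surfaces, and suppose that their continuations lie in sets $\mathcal S_i$. Suppose also that any sequence $\Sigma_j\in\mathcal S_{i_j}$, $i_j\to\infty$, has a subsequence consisting of continuations of one member of $\mathcal S$. Then $\mathcal S$ is finite, and continuation is a bijection $\mathcal S\to\mathcal S_i$ for large $i$. Indeed, nondegenerate surfaces are isolated, so $\mathcal S$ is countable. If it were infinite, we could take for $\Sigma_j$ a continuation of its $j$-th member, with $i_j$ so large that the first $j$ members have distinct continuations.
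\end{rmk}

Finally, we need a general position lemma. Statements of this type go back to B\"ohme and Tromba \cite{BT}. For $R=\infty$, compare \cite{F}.

\begin{lem}\label{generic}
(a) For $R\leq\infty$, the regular links in $S^3_R$ are residual.

(b) For $R<\infty$, over the interior of a generic path of links in $S^3_R$, every minimal surface is immersed, has no triple point, and has no double point whose tangent planes form a complex pair.

(c) For $R<\infty$, a generic link in $S^5_R$ bounds only embedded nondegenerate surfaces. Over the interior of a generic path, all the surfaces are embedded.

When $R<\infty$, it is enough to perturb on a set of arcs meeting every component. Then (a) holds also for curves with cusps, and the conclusion of (b) holds at the interior points of the surfaces bounded by a generic immersed link.
\end{lem}

\begin{proof}
Let $\Sigma$ have branch points of orders $m_1,\dots,m_k$. Near a branch point of order $m$, with parameter $\zeta$, it is an $(m+1)$-valued graph of size $O(|\zeta|^{m+2})$ over its tangent plane \cite{MW}. We describe nearby surfaces with the same branching in two steps. First we move the branch point and its tangent plane by an isometry, cut off on the surface. This uses $n+2(n-2)$ parameters. Then we add a normal section which is $O(|\zeta|^{m+3/2})$ in the scale invariant $C^{2,1/2}$ norm.

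Without these weights, the Jacobi operator with Dirichlet conditions has index $0$. This includes the ends of Definition 2.2, whose model operators are invertible; there we use sections whose local norm tends to $0$. The weight excludes the harmonic polynomials of degree at most $m+1$, so it lowers the index by $(n-2)(2m+3)$. For a fixed boundary, the problem therefore has index $\sum_j(2-2(n-2)m_j)$. This is at most $-2$ if $k\geq1$.

Now let the boundary vary. An element of the cokernel is a Jacobi field $u$ on $\Sigma$ minus the branch points. By Green's formula, it has zero Cauchy data on the arcs being perturbed, so it vanishes by unique continuation. For immersed $\Sigma$, the same argument shows that the $1$-jets of a Jacobi field at finitely many interior points can be prescribed. Indeed, an obstruction would be a distribution $u$ supported at these points with $Ju$ of order at most $1$, which forces $u=0$.

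For $R=\infty$, we realize a variation of $L$ by a diffeomorphism of the form $(r,\omega)\mapsto(r,\Phi(\omega))$ near infinity. The pulled back metric depends smoothly on $\Phi$ in the uniform $C^k$ norms. The surface is smooth up to $S^3_\infty$ \cite{Li}, and $J$ is a uniformly degenerate operator with indicial roots $-1$ and $2$. So $u=e^{-2r}u_\infty+\cdots$ \cite{M1}. Green's formula gives $u_\infty=0$. Then $u$ vanishes to infinite order, and $u=0$ by \cite{M2}.

The lemma now follows from the Sard--Smale theorem, applied to countably many charts. After allowing the points to move on $\Sigma$, the codimensions are as follows. For $n=4$, a nontransverse double point has codimension $1$, while a triple point and a complex pair have codimension $2$. For $n=6$, a double point has codimension $2$.
\end{proof}

\section{Degenerations at a Double Point}

In this section, we will describe the curvature that can concentrate where two sheets meet. We start with the possible models at a transverse intersection. The first lemma is an analogue of Schoen's theorem on the catenoid \cite{Sc}. Its genus zero part is due to Hoffman and Osserman \cite{HO}, and related results under extra hypotheses are in \cite{Le} and \cite{EFM}. The idea of adding minimal surfaces along a correspondence appears in \cite{RT}.

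\begin{lem}\label{twoends}
Let $M\subset\BR^n$ be a complete, connected, oriented, embedded minimal surface of finite total curvature with two ends of multiplicity one. Suppose that the tangent planes $\Pi_1,\Pi_2$ at infinity meet only at $0$ and do not form a complex pair. Then $M$ is an annulus, and $n\geq5$.
\end{lem}

\begin{proof}
Write $M=\bar M-\{P_1,P_2\}$ with $\bar M$ of genus $g$, and let $\alpha,\beta$ be the null vectors of $\Pi_1,\Pi_2$. The form $\phi=\partial X$ is a nowhere zero $\BC^n$-valued section of $K_{\bar M}(2P_1+2P_2)$, a line bundle of degree $d=2g+2$. On $\bar M\times\bar M$, consider
$$F(p,q)=\phi(p)\cdot\phi(q).$$
We have $F(P_1,P_2)\neq0$. In a local trivialization $F=-\frac12(\phi(p)-\phi(q))^2$. So the divisor of $F$ is $k\Delta+D$, where $\Delta$ is the diagonal, $k\geq2$, and $D$ does not contain $\Delta$. Let $E$ be the sum of the four curves $\{p=P_j\}$, $\{q=P_j\}$, none of which lies in $D$. Then
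$$D\cdot E=4(d-k),\qquad D\cdot\Delta=2d-k(2-2g),$$
and therefore $D\cdot(E-\Delta)=d(2-k)\leq0$.

Suppose that $D\neq0$, and let $D'$ be the normalization of a component. The map $Y=X(p)-X(q)$ is harmonic on $D'$, and it is conformal because $F=0$ there. It is not constant, as $M$ is embedded and is not invariant under a translation. Let $s_\Delta,s_E$ be local equations of $\Delta,E$. Since $X$ is a Lipschitz function of $1/\zeta$ on an end with coordinate $\zeta$, we have $|Y|\leq C|s_\Delta/s_E|$. Also $\Delta_{D'}\log|Y|=2|Y^\perp|^2/|Y|^4$ in the metric induced by $Y$. So the local functions $\log|Y|-\log|s_\Delta/s_E|$ extend subharmonically across the zeros and poles. Their Laplacians define a measure on $D'$ of total mass $2\pi D'\cdot(E-\Delta)$. Hence
$$\int_{D'}\frac{|Y^\perp|^2}{|Y|^4}\leq\pi\,D'\cdot(E-\Delta).$$
Summing over the components, we get $Y^\perp\equiv0$. So $Y(D')$ lies in a plane through the origin.

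As $Y$ is not constant, it has a pole, where, say, $p=P_1$. There $q\neq P_2$, so the directions $Y/|Y|$ approach $\Pi_1$. The plane is therefore $\Pi_1$, and $\partial Y$ is a multiple of a fixed vector $\gamma\in\{\alpha,\bar\alpha\}$. But $\partial Y\cdot\phi(p)=0$, and $p$ is not constant on $D'$. Thus $\gamma\cdot\phi\equiv0$ on $\bar M$. This is false at $P_2$ if $\gamma=\alpha$, and at $P_1$ if $\gamma=\bar\alpha$.

Hence $D=0$, and the two intersection numbers give $k=d$ and $g=0$. Now $\phi=(\alpha\zeta^{-2}+b\zeta^{-1}+\beta)\,d\zeta$ with $b$ real. The equation $\phi\cdot\phi=0$ says that $b\perp\Pi_1+\Pi_2$ and $|b|^2=-2\alpha\cdot\beta\neq0$. So $n\geq5$.
\end{proof}

We will also meet two sheets which come together along the boundary. We say that curves $\Gamma_i\subset S_R^{n-1}$ have a \emph{double strand} at $x$ if, in a fixed ball about $x$, they consist of two oppositely oriented arcs which converge smoothly to arcs through $x$, and whose difference $d_i$ satisfies $|d_i'|\leq C|d_i|^{1/2}$. The \emph{width} $w=|d_i|$ is allowed to vanish.

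Let $p$ lie on a strand. In the Klein model, use coordinates centered at $p$: one along the strand, a coordinate $h$ along the inner normal of the sphere, and the remaining ones $y$. On $\Gamma_i$, and hence on its convex hull,
\begin{equation}\label{wedge}
h\geq0,\qquad |y|\leq C(h+w(p)).
\end{equation}
Let $\Theta(p,s)$ be the area ratio in $B_s(p)$ of a minimal surface bounded by $\Gamma_i$. On $\Gamma_i\cap B_s(p)$, the component of $X-p$ normal to $\Gamma_i$ is $O(w(p)+s^2)$. So the monotonicity formula gives
\begin{equation}\label{mono}
\Theta(p,s)\leq(1+Cs')\,\Theta(p,s')+Cs'+Cw(p)/s,\qquad w(p)\leq s\leq s'.
\end{equation}
From now on, we decrease $\eta$ whenever it is convenient.

\begin{lem}\label{sheets}
Let $\Sigma$ be an immersed minimal surface bounded by $\Gamma_i$, and let $p$ lie on a double strand. Suppose that $100w(p)\leq s\leq\eta^2$ and $\int_{\Sigma\cap B_{s/\eta}(p)}|A|^2\leq\eta$. Then, in $B_s(p)$ and at distance more than $s/10$ from the strands, $\Sigma$ is close to $k$ half-planes bounded by the tangent line, where $k=0$ or $2$. The number $k$ is the same at all nearby points and smaller scales which satisfy $100w\le s$. If $k=2$, then $\Sigma\cap B_{s/2}(p)$ consists of two graphs with $|A|\leq C/s$, one bounded by each strand.
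\end{lem}

\begin{proof}
Let $\eta\to0$, and rescale by $1/s$. The strands converge to two parallel lines, possibly equal, and the limit is flat away from them. By \eqref{wedge}, it contains no plane, and no half-plane parallel to $\{h=0\}$. So it consists of half-planes bounded by the lines, and possibly the strip between them. Thus $k$ is defined for small $\eta$, and it is locally constant in $(p,s)$.

At the scale $s=100w$ the two lines are distinct, and each bounds exactly one piece. So we have either two half-planes or the strip. Where $w=0$, we have $k=2$ at small scales, since $\Sigma$ is a smooth immersion. If $k=2$, each cross section consists of two arcs, one leaving each strand. The curvature estimate for a single boundary arc then applies to each sheet.
\end{proof}

The next lemma says that a sheet cannot turn along a long annulus.

\begin{lem}\label{annulus}
Let $d$ be the distance from a point. Suppose that, at each scale $s_1\leq d\leq s_2\le\eta$, a minimal sheet is $\eta$-close in scaled $C^2$ to some plane through the point, or to some half-plane, its boundary being on one strand. Then its tangent planes on $\{\Lambda s_1\leq d\leq s_2/\Lambda\}$ differ by at most $C\Lambda^{-c}$, where $c>0$.
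\end{lem}

\begin{proof}
Let $\gamma_s$ be the curve $\{d=s\}$. Take a constant unit vector $V$ tangent to the sheet at a point of $\gamma_s$, and tangent to the strand in the boundary case. Along $\gamma_s$ we have $|V^\perp|\leq C\int_{\gamma_s}|A|+Cs$. The frame defined by $V^\top$ has connection form at most $C(|V^\perp||A|+1)$. So the Gauss--Bonnet formula gives
$$\int_{s\leq d\leq s'}|A|^2\leq Cs\int_{\gamma_s}|A|^2+Cs'\int_{\gamma_{s'}}|A|^2+Cs'.$$
Thus $E(T)=\int_{|\log(d/s)|\leq T}|A|^2$ satisfies $E\leq CE'+Cse^T$. Integrating this inequality and using the elliptic estimates, we get $d|A|\leq C((s_1/d)^c+(d/s_2)^c)$. Now integrate $|A|$ radially.
\end{proof}

For the rest of the section, let $\Sigma_i$ be immersed minimal surfaces in $\BH^n$, with bounded area and total curvature. We assume that they converge smoothly in a punctured neighborhood of $x$ to two sheets, with tangent planes $\Pi_1,\Pi_2$ at $x$, in one of two ways:
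\begin{itemize}
\item[(I)] the sheets are smooth disks through the interior point $x$;
\item[(II)] the boundaries have a double strand at $x$, and the sheets are smooth half-disks, transverse to the sphere, one on each strand.
\end{itemize}

A \emph{bubble} is a sequence $(x_i,s_i)\to(x,0)$ such that the surfaces rescaled by $1/s_i$ at $x_i$ converge smoothly, with multiplicity one, to a connected embedded surface $M$ with two ends. The ends have multiplicity one and are tangent at infinity to $\Pi_1$ and $\Pi_2$. Either $M$ has no boundary, or it is bounded by two distinct parallel lines, and each end is a half-plane end on one of the lines. The following is a version of the usual bubbling analysis (compare \cite{Ro}).

\begin{lem}\label{bubbles}
After passing to a subsequence, there are finitely many bubbles $(x_i^k,s_i^k)$ with the following property. For every $\tau>0$ there are $s$ and $\Lambda$ such that, for large $i$, the balls $B(x_i^k,\Lambda s_i^k)$ are disjoint, and the part of $\Sigma_i\cap B_s(x)$ outside them consists of two sheets whose tangent planes are within $\tau$ of $\Pi_1$ and $\Pi_2$. If there is no bubble, the convergence at $x$ is smooth. If $\Pi_1\cap\Pi_2=0$, there is at most one bubble.
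\end{lem}

\begin{proof}
Let $m$ be the total curvature concentrating at $x$. We use induction on the integer part of $m/\eta$, treating case (I) before case (II), and allowing the sequence to have been rescaled already. If $m<\eta$, the convergence is smooth.

Otherwise, let $B(x_i,\lambda_i)$ be a smallest ball near $x$ which contains total curvature $\eta/2$. Shrink a radius $s$, starting from a small fixed value. Stop at the first radius $s_i$ at which either $s=\lambda_i$, or $\Sigma_i\cap(B_{2s}(x_i)-B_{s/2}(x_i))$ ceases to be $\eta$-close to two planes through $x_i$ (two half-planes in case (II)). Then $s_i\to0$. Rescale by $1/s_i$ at $x_i$, and let $M$ be a limit. By Lemma \ref{annulus}, it has two ends, tangent to $\Pi_1$ and $\Pi_2$.

We apply the monotonicity formula to $M$. The density at infinity is $2$ in case (I) and $1$ in case (II). A boundary line contributes at most $1/2$ to the density at a point off that line, and nothing at a point on it, as in \cite{EWW}. So the density of $M$ is at most $2$ at interior points, at most $3/2$ on a single line, and at most $1$ on a double line. Equality at any point makes $M$ flat.

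Suppose that $M$ is not flat. Then the lines are distinct, since a double line has density $1$ far out. All densities are $1$, or $1/2$ on the lines. So the convergence is smooth and $M$ is embedded. It is connected, since a component with one end would be flat. Thus $(x_i,s_i)$ is the only bubble.

Suppose that $M$ is flat. It then consists of translates of the two planes or half-planes. At the scale $\lambda_i$ there are no concentration points and the limit is not flat. So $\lambda_i/s_i\to0$, and the origin is a concentration point. Every concentration point lies on both sheets. The half-planes are transverse to $\{h=0\}$, so each such point is again of type (I) or (II). By the choice of $s_i$, one of two things happens. Either there is a second concentration point, and then each has mass at most $m-\eta$. Or we started in case (II), and the origin is of type (I). In both cases the induction applies at each concentration point.

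If $\Pi_1\cap\Pi_2=0$, we are in case (I), and translates of the planes have at most one common point. So the flat case does not occur.
\end{proof}

Now, we can prove the main result of the section.

\begin{thm}\label{necks}
(a) Suppose that $\Pi_1\cap\Pi_2=0$ and that the planes do not form a complex pair. Then, along a subsequence, either the convergence at $x$ is smooth, or $\Sigma_i$ is an annulus near $x$. If $n=4$, the convergence is smooth.

(b) Suppose that $n=4$ and $\Pi_1\cap\Pi_2\neq0$. Then $\Sigma_i$ can be modified near $x$, keeping its boundary and its relative normal Euler number, so that it consists there of two disks with tangent planes close to $\Pi_1$ and $\Pi_2$. In particular, concentration at $x$ does not change $e(\cdot,v)$ in the limit.
\end{thm}

\begin{proof}
Part (a) follows from Lemmas \ref{bubbles} and \ref{twoends}.

For (b), let $M$ be a bubble, and let $y\neq0$ be a linear function vanishing on $\Pi_1+\Pi_2$. It is harmonic on $M$. If $M$ has no boundary, then $y=\pm b\log|X|+O(1)$ on the two ends, because the total flux is zero. If $b=0$, then $y$ is constant. If $M$ has boundary, then $y$ is constant on each line and grows sublinearly, so on each end it tends to its value on that line. If these two values agree, then $y$ is constant.

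So the two boundary curves of a large compact piece of $M$ are either separated by a hyperplane, or are disjoint curves in a hyperplane. Either way, their linking number is zero. Replace the corresponding piece of $\Sigma_i$ by two disks, graphs of small slope over $\Pi_1$ and $\Pi_2$. The piece was embedded, and the disks have intersection number zero. By \eqref{euler}, applied in the ball or half-ball of the bubble, the relative Euler number is unchanged. Doing this at every bubble proves (b).
\end{proof}

\section{Invariance}

In this section and the next, $R<\infty$ is fixed. By Lemma \ref{compact} and Theorem \ref{necks}(a), the surfaces bounded by a regular link with Euler characteristic at least $\chi$ form a smoothly compact set. They are nondegenerate, so the set is finite. Hence \eqref{Z} defines $Z_L\in\BZ[a^{\pm1}]((z))$. We will prove that it depends only on the isotopy class of $L$.

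Fix $\chi$. An open set $U$ of varifolds in $\BH^6$ is \emph{admissible} for a link $\Gamma\subset S^5_R$ if no minimal surface bounded by $\Gamma$, with Euler characteristic at least $\chi$, lies in $\partial U$. In this case, take a generic link near $\Gamma$ in $S^5_R$. Let $\deg_\chi(\Gamma,U)$ be the sum of $(-1)^{\ind}$ over the surfaces in $U$ which it bounds and which have Euler characteristic exactly $\chi$.

\begin{lem}\label{degree}
The number $\deg_\chi(\Gamma,U)$ is well defined. It is constant along any path of links for which $U$ stays admissible.
\end{lem}

\begin{proof}
By Lemma \ref{compact}, no immersed surface with Euler characteristic at least $\chi$ over a nearby path lies in $\partial U$. Choose that path generic, as in Lemma \ref{generic}(c). All the surfaces over it have density $1$, so Lemma \ref{compact} gives smooth compactness. Now apply Lemma \ref{white}.
\end{proof}

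By the convex hull property, a link in $S^3_R$ bounds the same surfaces in $\BH^6$ as in $\BH^4$. The Jacobi operator in the two new directions is $-\Delta+2$, so the index and the nullity are also the same. The next lemma is the source of the weight $1-z^2$.

\begin{lem}\label{local}
Let $L\subset S^3_R$ be regular, let $\Sigma$ be a minimal surface bounded by $L$, and let $U$ be a small neighborhood of $\Sigma$. Then $\deg_\chi(L,U)$ is the coefficient of $z^{-\chi}$ in $(-1)^{\ind\Sigma}z^{-\chi(\Sigma)}(1-z^2)^{N(\Sigma)}$.
\end{lem}

\begin{proof}
Let $X_0:S\to\BH^4$ parametrize $\Sigma$. Choose a solution $\psi$ of $\Delta\psi=2\psi$ on $\Sigma$ which takes different values at the two preimages of each double point. Push $L$ in the fifth direction by $\sigma\psi$, for small $\sigma>0$. Let $\Gamma\subset S^5_R$ be a generic link within $o(\sigma)$ of the result.

By Theorem \ref{necks}(a), the surfaces to be counted converge to $\Sigma$ as $\sigma\to0$, smoothly except at some set of double points, near each of which they are annuli. A set of $k$ double points gives Euler characteristic $\chi(\Sigma)-2k$. So it is enough to fix such a set, and to show that it contributes $(-1)^{\ind\Sigma+k}$.

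\medskip
\noindent\textbf{Claim 1:} The count reduces to a function of $3k$ complex variables.

Conformal structures near that of $S$, modulo diffeomorphisms fixing $\partial S$ pointwise, are parametrized by a variable $y$. It consists of a $C^{2,1/2}$ reparametrization of the boundary, taken modulo automorphisms, and of finitely many moduli, which we support away from the double points and the boundary. At each chosen double point, fix holomorphic coordinates centered at its two preimages. Take points $p,q$ in these charts, let $\zeta,\zeta'$ be the coordinates recentered at $p,q$, and glue by $\zeta\zeta'=t$. Then $y$ and $\xi=(p_j,q_j,t_j)_{j\leq k}$ are the standard plumbing coordinates near the nodal surface. Our surfaces lie in this chart, with $\xi\to0$ as $\sigma\to0$.

Let $X$ be the unique harmonic map with boundary values $\Gamma$, and let $\mathcal E(y,\xi)$ be its energy. The critical points of $\mathcal E$ are the minimal surfaces. At an immersed one, the Hessian is Fredholm and has the same index and nullity as the second variation of area (compare \cite{EM}). Indeed, modulo diffeomorphisms, both come from the Hessian of the energy in the map and the conformal structure together, by minimizing over a positive subspace.

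As $\sigma$ and all the $t_j$ tend to $0$, the map $X$ and its first derivatives in $y$ converge, away from the nodes, to those for $S$ and $L$. This is because they are bounded by the maximum principle, isolated singularities of bounded solutions are removable, and the Dirichlet problem has a unique solution. For the same reason, the fifth coordinate in the hyperboloid model is $X_5=\sigma(\psi+o(1))$ away from the nodes. Also $X_5,X_6=O(\sigma)$ everywhere.

Since $\Sigma$ is nondegenerate, the equation $\partial_y\mathcal E=0$ has a unique solution $y(\xi)$ near $S$, and $\partial_y^2\mathcal E$ has index $\ind\Sigma$ there. Put $E(\xi)=\mathcal E(y(\xi),\xi)$. We must show that $\nabla E$ has degree $(-1)^k$.

The Hopf differential $Q=\langle X_\zeta,X_\zeta\rangle d\zeta^2$ is holomorphic. Varying $p$, $q$ or $\log t$ reglues the neck by the vector field $\partial_\zeta$, $\partial_{\zeta'}$ or $\zeta\partial_\zeta$. Let $G_p,G_q,G_t$ be the integrals $\frac1{2\pi i}\oint$ of $Q$, contracted with these fields, around the neck. Then, up to nonzero real constants, the components of $\nabla E$ at this neck are
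$$(\overline{G_p},\overline{G_q})\qquad\text{and}\qquad\overline{G_t/t}.$$

\medskip
\noindent\textbf{Claim 2:} Let $\alpha=\partial_\zeta X_0$ and $\beta=\partial_{\zeta'}X_0$ at the double point, and put $T(p,q)=2\Re(\alpha p-\beta q)$. Let $\kappa$ be small, let $|(p,q)|\leq\kappa$, and let $\sigma$ and all the $t_j$ be small depending on $\kappa$. Put $\ell=\log(\kappa^2/|t|)$. Then there is $b\in\BR^6$ such that, with $\lambda=|b|+|t|^{1/2}$,
\begin{gather*}
2\ell b=T(p,q)+O(\kappa^2),\qquad G_t=|b|^2-2t\,\alpha\cdot\beta+O(\kappa\lambda^2),\\
G_p=2\alpha\cdot b+O(\kappa\lambda),\qquad G_q=-2\beta\cdot b+O(\kappa\lambda).
\end{gather*}

The neck $\{|\zeta|,|\zeta'|\leq\kappa\}$ is a cylinder of length $\ell$, with coordinate $\log|\zeta|$. Put $\mu=|\zeta|+|\zeta'|$. Use normal coordinates at the double point, and let $m$ be the average of $X$ over the circles. The equation is $\Delta X=B(X)(\nabla X,\nabla X)$, with $B(0)=0$. The Euclidean harmonic extension of the boundary values has $\ell m'=T(p,q)+O(\kappa^2)$, and its oscillating part is $2\Re(\alpha\zeta+\beta\zeta')+O(\kappa\mu)$.

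Consider maps with $m'=O(\kappa/\ell+\mu)$ and $X-m=O(\mu)$ in local H\"older norms. The nonlinear term then has average $O(\kappa)(|m'|^2+\mu^2)$ and oscillating part $O(\kappa)(\kappa/\ell+\mu)\mu$. Inverting $\Delta$ by Fourier series, we see that it changes $m'$ by $O(\kappa^2)(\kappa/\ell+\mu)$, and $X-m$ by $O(\kappa^2\mu)$. Here the resonant modes $\pm1$ cost a factor $\ell$, which is absorbed by the factor $1/\ell$. So the contraction principle gives a solution with these bounds, and by uniqueness it is $X$.

Let $2b$ be the value of $m'$ at the middle of the neck. By Gronwall's inequality, $m'=2b+O(\kappa)(|b|+\mu)$. This gives the formula for $b$, and
$$\zeta X_\zeta=\alpha\zeta+b-\beta\zeta'+O(\kappa)(\mu+|b|).$$
Square this, using $\alpha\cdot\alpha=\beta\cdot\beta=0$. Compute $G_t$ on the circle $|\zeta|=|t|^{1/2}$, $G_p$ on $|\zeta|=\lambda$, and $G_q$ on $|\zeta'|=\lambda$. The claim follows.

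\medskip
\noindent\textbf{Claim 3:} The degree of $\nabla E$ is $(-1)^k$.

Note that $T:\BC^2\to\BR^4$ is an isomorphism and $\alpha\cdot\beta\neq0$, as $L$ is regular. Choose $\kappa,\tau_1,\sigma,\tau_0$ small, in this order. Consider the product of the domains $\{|(p,q)|\leq\kappa,\ \tau_0\leq|t|\leq\tau_1\}$. At each neck, the following hold whatever the variables of the other necks are.

(i) If $|(p,q)|=\kappa$, then $|t|^{1/2}\ll|b|$. So $(\overline{G_p},\overline{G_q})$ is a positive multiple of $T^*T(p,q)+O(\kappa^2)$, and it has positive inner product with $(p,q)$.

(ii) Suppose that $|t|=\tau_1$ and $G_p=G_q=0$. Then the component of $b$ in $\BR^4$ is $O(\kappa\lambda)$, and the rest is $O(\sigma)$. So $|b|=O(\kappa|t|^{1/2})$, and $G_t=-2t\,\alpha\cdot\beta\,(1+O(\kappa))$.

(iii) If $|t|\leq\tau_0$, then $\Re G_t>0$. Indeed, the average $m_5$ of $X_5$ changes across the neck by at least $c\sigma$, by the choice of $\psi$. The equation $\Delta X_5=|\nabla X|^2X_5$ gives $m_5''=O(\sigma)(|b|^2+\mu^2)$. So this change is $\ell$ times the middle value of $m_5'$, up to $O(\sigma\kappa^2)$. Hence $\lambda\geq c'\sigma/\ell$, and $|b|^2\gg|t|$.

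By (iii), the domain contains all the surfaces to be counted. Conversely, its critical points lie in $U$. Deform $G_t$ linearly to $|\alpha\cdot\beta|\tau_1-2t\,\alpha\cdot\beta$. By (i)--(iii), no zero appears on the boundary. Then deform $(\overline{G_p},\overline{G_q})$ linearly to $(p,q)$. We arrive at a product map. Its $(p,q)$ factors have degree $1$. Each $t$ factor is antiholomorphic with one simple zero, at $|t|=\tau_1/2$, and so has degree $-1$. The real constants do not matter, since all the factors have even dimension.
\end{proof}

\begin{thm}\label{inv}
Isotopic regular links in $S^3_R$ have the same $Z_L$.
\end{thm}

\begin{proof}
Join them by a path $L_s$ as in Lemma \ref{generic}(b), and fix $\chi$. The pairs $(s,\Sigma)$ with $\chi(\Sigma)\geq\chi$ form a compact set in the varifold topology. Any concentration point of a sequence in this set is a double point of the limit. By Theorem \ref{necks} and \eqref{euler}, $\delta$ is a continuous function on the set.

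Fix an integer $d$. Near any parameter $s_0$, there is thus an admissible $U$ which contains exactly those of the surfaces which have $\delta=d$. The number $\deg_\chi(L_s,U)$ does not depend on the choice of $U$, and it is locally constant by Lemma \ref{degree}. By Lemma \ref{local}, at each end of the path it is the coefficient of $a^{2d}z^{-\chi}$ in $Z_{L_s}$.
\end{proof}

\section{The Skein Relation}

In this section, we will compute $Z_L$. By Theorem \ref{inv}, we may place a skein triple in any convenient position.

Take coordinates $(x,y)\in(-3,3)\times\BC$ on a ball in $S^3_R$, and a smooth function $f\geq0$ whose zero set is $I=[-1,1]$. Let $L_*$ be an immersed link which meets this chart in the oppositely oriented strands $y=0$ and $y=f(x)$, and is embedded elsewhere. For small $\e>0$, define three links.
\begin{itemize}
\item $L_-^\e$: move the second strand to $y=f+\e$ on $|x|\leq2$, cutting off the change in $2\leq|x|\leq3$.
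\item $L_+^\e$: use $y=(f+\e)e^{i\vartheta(x)}$ instead, where $e^{i\vartheta}$ makes one full turn on $|x|\leq1/2$. Choose the direction which gives two positive crossings.
\item $L_0^\e$: delete the part $|x|<1/2$ of $L_-^\e$, and close up the two ends with convex caps of fixed shape and size $\e$.
\end{itemize}
Changing one of the two crossings of $L_+^\e$ gives $L_-^\e$, and smoothing it gives $L_0^\e$, up to isotopy. Every skein triple arises in this way.

In $S^5_R$ we have $y\in\BR^4$, so the loop $e^{i\vartheta}$ can be contracted through unit vectors. This gives a path $\Gamma_s^\e$ of embedded links from $L_-^\e$ to $L_+^\e$. As $\e\to0$, these converge smoothly to $L_*$, uniformly in $s$, with a double strand at each point of $I$.

Let $L_c$ be the curve with two cusps obtained by deleting the interior of $I$ from $L_*$. By Lemma \ref{generic}, we can perturb $L_*$ outside the chart so that $L_c$ is regular, and so that the surfaces bounded by $L_*$ satisfy the conclusion of Lemma \ref{generic}(b) in the interior. We also make the three links regular and the path $\Gamma^\e_s$ generic, by perturbations of size $O(\e^2)$ in every $C^k$. These do not affect any estimate.

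\begin{lem}\label{dich}
Let $\Gamma_i$ be $\Gamma_{s_i}^{\e_i}$ or $L_0^{\e_i}$ with $\e_i\to0$, or else $L_*$. Let $\Sigma_i$ be minimal surfaces bounded by $\Gamma_i$ with $\chi(\Sigma_i)\geq\chi$. Then, along a subsequence, one of the following holds.

(A) The limit is a minimal surface bounded by $L_*$, with Euler characteristic at least $\chi$. At every point of $I$, we are in case (II) of Section 3.

(B) The limit is a minimal surface bounded by $L_c$. At any points of $\Sigma_i$ tending to $I$, the surfaces rescaled by the inverse width subconverge smoothly to the flat strip, or capped half-strip, between the strands.

Only (B) occurs for $L_0^{\e_i}$, and only (A) occurs for $L_*$.
\end{lem}

\begin{proof}
The areas and total curvatures are bounded. Let $V$ be a varifold limit. Away from $I$, the proof of Lemma \ref{compact} applies. Call a point of $I$ exceptional if it is a concentration point or a limit of caps.

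Any tangent cone of $V$ at a point $x\in I$ is flat away from the tangent line of $I$, and it lies in a wedge by \eqref{wedge}. So it consists of some number $k(x)$ of half-planes bounded by that line. By Lemma \ref{sheets}, $k$ is locally constant at the nonexceptional points, with value $0$ or $2$. Now let $x$ be exceptional. The limiting curvature in $B_{2s}(x)-\{x\}$ tends to $0$ with $s$. Apply Lemma \ref{sheets} at the points at distance $s$ from $x$, at a scale comparable to $s$. This shows that the number of sheets on each side of $x$ is $k(x)$. Hence $k\equiv0$ or $k\equiv2$ on $I$. For $L_*$, we have $k=2$. For $L_0^{\e_i}$, we have $k=0$, since the convex hulls stay away from the midpoint of $I$.

Suppose that $k\equiv2$. By Lemma \ref{sheets}, the two sheets converge smoothly away from the concentration points. Around such a point, the limit consists of two punctured half-disks. By orientation, each is bounded by a single strand. As in Lemma \ref{compact}, they extend to smooth unbranched half-disks, transverse to the sphere. This is (A).

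Suppose that $k\equiv0$. Then \eqref{mono}, which holds at the caps as well, gives $\Theta(p_i,s_i)\leq Cw(p_i)/s_i+o(1)$ whenever $p_i$ tends to $I$ along a strand and $w(p_i)\le s_i\to0$. By interior monotonicity, the points of $\Sigma_i$ near $I$ lie within $Cw$ of the strands. So a limit at the scale of the width lies within bounded distance of its boundary, which is that of a strip or a capped half-strip.

The squared distance from a line parallel to the strip is strictly subharmonic on minimal surfaces. By the maximum principle, applied after translating along the strip if necessary, the limit lies in the plane of the strip. It has multiplicity $0$ outside the boundary. Inside, the multiplicity is positive because the limit current has this boundary. It is at most $1$ because the first variation is bounded by the length of the boundary. Now Allard's theorems give (B).
\end{proof}

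\begin{thm}\label{skein}
$a^{-1}Z_{L_+}-aZ_{L_-}=(a^{-1}-a)\,z\,Z_{L_0}$.
\end{thm}

\begin{proof}
We work up to a fixed order $z^{-\chi}$, and take $\e$ small. Let $\mathcal A$ be the set of surfaces bounded by $L_*$ with Euler characteristic at least $\chi$. It is compact by Lemma \ref{dich}. Its members have density $1$ along $I$, while the surfaces bounded by $L_c$ all miss a fixed ball about the midpoint of $I$. So the surfaces bounded by $\Gamma_s^\e$ fall into two separated classes, A and B. Accordingly, write $Z_{L_\pm^\e}=Z_\pm^A+Z_\pm^B$.

\medskip
\noindent\textbf{Claim 1:} $Z_+^B=Z_-^B=zZ_{L_0^\e}$.

Let $\Sigma$ be bounded by $L_c$, and take any of the three links. Using cutoff functions, adjust the boundary of $\Sigma$ and join it to the ruled band between the strands, at a place which tends slowly to the cusps as $\e\to0$. The resulting surfaces satisfy the hypotheses of Lemma \ref{persist}, with $\rho=f+\e$ along the band.

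Conversely, consider a sequence as in case (B). As $L_c$ is regular, Theorem \ref{necks}(a) shows that it converges smoothly away from $I$. By (B), it therefore consists of normal graphs over these approximations, with norm tending to $0$. So it consists of continuations of its limit.

By Remark 2.1, the surfaces of class B for each of the three links correspond bijectively to the surfaces bounded by $L_c$. The correspondence preserves the index, and the double points with their signs. It preserves the Euler characteristic for $L_0^\e$, and lowers it by $1$ for $L_\pm^\e$. The claim follows.

\medskip
\noindent\textbf{Claim 2:} $Z_+^A=a^2Z_-^A$.

Fix a framing $v$ of $L_*$, and transfer it to $L_\pm^\e$. At a point of $I$, the tangent planes of the two sheets share a line. So Lemma \ref{dich} and Theorem \ref{necks} show that $e(\cdot,v)$ is continuous on $\mathcal A$. They also show that a surface bounded by $L_\pm^\e$ has the same Euler number as the nearby members of $\mathcal A$.

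Choose disjoint small neighborhoods $U_j$ of the compact sets $\{e(\cdot,v)=j\}\subset\mathcal A$. For small $\e$, they are admissible for all the links $\Gamma_s^\e$. By Lemmas \ref{degree} and \ref{local}, the sum of $(-1)^{\ind\Sigma}z^{-\chi(\Sigma)}(1-z^2)^{N(\Sigma)}$ over the surfaces of class A with $e(\Sigma,v)=j$ is the same for $L_+^\e$ and $L_-^\e$. Changing a negative crossing to a positive one increases $\lk(L,L^v)$ by $2$. So by \eqref{euler}, the value of $\delta$ corresponding to $j$ is larger by $1$ for $L_+^\e$. This proves the claim.

\medskip
The two claims give $a^{-1}Z_{L_+}-aZ_{L_-}=(a^{-1}-a)zZ_{L_0}$ to the chosen order. By Theorem \ref{inv}, the three series do not depend on $\e$. So the identity holds to all orders.
\end{proof}

\begin{thm}\label{ball}
For $R<\infty$ and every regular link $L\subset S^3_R$, we have $Z_L(a,z)=z^{-1}P_L(a,(a^{-1}-a)z)$.
\end{thm}

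\begin{proof}
By the convex hull property, a great circle bounds only the totally geodesic disk, which is strictly stable. So $Z=z^{-1}$ for the unknot. Both sides are link invariants which satisfy the relation of Theorem \ref{skein}. As $(a^{-1}-a)z$ is not a zero divisor, this relation and the value on the unknot determine the invariant.
\end{proof}

\section{The Asymptotic Problem}

Now let $L\subset S^3_\infty$, and let $\mathcal C$ be the geodesic cone on $L$. Take $R_i\to\infty$. Let $L_i\subset S^3_{R_i}$ be regular links whose hyperbolic $C^k$ distance from $\mathcal C\cap S^3_{R_i}$ tends to $0$ for every $k$. We first show that nothing escapes to infinity. For complete surfaces, there is a related result in \cite{F}.

\begin{lem}\label{collar}
For every $\tau>0$ there is $r_0$ such that, for large $i$, every minimal surface $\Sigma_i$ bounded by $L_i$ is, in $\{r\geq r_0\}$, a single normal graph of norm at most $\tau$ over the cone on $L_i$.
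\end{lem}

\begin{proof}
Use polar coordinates $(r,\omega)$, and regard $L_i$ as a curve of length $|L_i|$ in the unit sphere. It can be touched from every normal direction by a spherical cap of fixed radius whose interior it avoids. In the Klein model, the convex hull property then gives $\operatorname{dist}(\omega,L_i)\leq C(1-\tanh r)\leq Ce^{-2r}$ on $\Sigma_i$. So $\Sigma_i$ lies within $Ce^{-r}$ of the cone.

The field $\frac{\cosh r-1}{\sinh r}\nabla r$ has divergence at least $1$ on every plane. With the monotonicity formula, this gives
\begin{equation}\label{area}
\Area(\Sigma_i\cap B_r)\leq|L_i|(\cosh r-1),\qquad r\leq R_i.
\end{equation}
Fix a large $r_1$. On $\{r\geq r_1\}$, let $s(\omega)$ be the arclength parameter of the point of $L_i$ nearest to $\omega$, and put $\Omega=\sinh r\,dr\wedge ds$. This is the pullback of the area form of the cone under a projection of degree one. So
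$$\int_{\Sigma_i\cap\{r\geq r_1\}}(dA-\Omega)\leq|L_i|(\cosh r_1-1).$$
On $\Sigma_i$ we have $|\Omega|\leq1+Ce^{-2r}$, and $\int e^{-2r}dA$ is bounded by \eqref{area}. Hence
\begin{equation}\label{excess}
\int_{\Sigma_i\cap\{r\geq r_1\}}|dA-\Omega|\leq C.
\end{equation}

Take points $p_i\in\Sigma_i$ with $r(p_i)\to\infty$, and move them to the origin by isometries. By \eqref{excess}, the areas are locally bounded. A varifold limit is supported on a totally geodesic plane or horodisk, and it has constant multiplicity by the constancy theorem. Both of these have infinite area, so \eqref{excess} forces the multiplicity to be $1$. By Allard's theorems the convergence is smooth, and the lemma follows.
\end{proof}

Now, we can prove the main result of the paper.

\begin{thm}\label{main}
The regular links form a residual subset of the space of smooth oriented links in $S^3_\infty$. A regular link $L$ bounds finitely many minimal surfaces of each Euler characteristic, and $Z_L(a,z)=z^{-1}P_L(a,(a^{-1}-a)z)$.
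\end{thm}

\begin{proof}
The first statement is Lemma \ref{generic}(a). Let $L$ be regular, and fix $\chi$. If $\Sigma$ is bounded by $L$, join it by a cutoff to the cone on $L_i$ near $r=R_i/2$. Lemma \ref{persist} then gives a continuation of $\Sigma$ bounded by $L_i$.

Conversely, let $\Sigma_i$ be bounded by $L_i$, with $\chi(\Sigma_i)\geq\chi$. Apply Lemma \ref{collar} outside a fixed ball, and the argument of Lemma \ref{compact} inside it. A subsequence converges to a minimal surface $\Sigma$ bounded by $L$. As $L$ is regular, the convergence is smooth by Theorem \ref{necks}(a). By Lemma \ref{collar}, $\Sigma_i$ is a normal graph over the approximation above, with norm tending to $0$. So it is the continuation of $\Sigma$.

By Remark 2.1, $L$ bounds finitely many surfaces with Euler characteristic at least $\chi$, and for large $i$ they correspond bijectively to those bounded by $L_i$. The correspondence preserves $\chi$, $\ind$, $N$ and $\delta$. Now apply Theorem \ref{ball} to $L_i$.
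\end{proof}

\begin{cor}
Let $K\subset S^3_\infty$ be a regular knot. Unless $P_K$ is a polynomial in the single expression $u=(a^{-1}-a)^2-z^2$, the knot $K$ bounds minimal surfaces of arbitrarily large genus. This applies whenever $P_K(a,z)\neq P_K(a^{-1},z)$, for example to every nontrivial torus knot.
\end{cor}

\begin{proof}
For a knot, $P_K\in\BZ[a^{\pm2},z^2]$. So we can write $P_K=\sum_kc_k(a)u^k$ with $c_k\in\BZ[a^{\pm2}]$. Put $t=1-z^2$, and let $g(\Sigma)$ be the genus. Theorem \ref{main} becomes
$$\sum_\Sigma(-1)^{\ind\Sigma}a^{2\delta(\Sigma)}(1-t)^{g(\Sigma)}t^{N(\Sigma)}=\sum_kc_k(a)(a^{-1}-a)^{2k}t^k.$$
Suppose that the genus is bounded. Then the left side is a finite sum. As $|\delta|\leq N$, its coefficient of $t^k$ involves only the powers $a^{2d}$ with $|d|\leq k$. But $(a^{-1}-a)^{2k}$ already involves both $a^{2k}$ and $a^{-2k}$. So each $c_k$ is constant.

Such a polynomial is invariant under $a\mapsto a^{-1}$. For a nontrivial torus knot, all the exponents of $a$ in $P_K$ are nonzero and have the same sign.
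\end{proof}

\section{Concluding Remarks}

Two examples illustrate the formula. For the positive Hopf link it gives
$$Z_L=a^2z^{-2}(1-z^2)+1.$$
The first term is the weight of two stable disks meeting once, and the second is the weight of an embedded annulus of even index. This is consistent with the annuli found by Nguyen near the standard Hopf link \cite{Ng}. For the positive trefoil it gives
$$zZ_K=z^2+(2a^2-a^4)(1-z^2).$$
So every regular positive trefoil bounds at least two disks with $\delta=1$, a disk with $\delta=2$, and a surface of genus at most one with $\delta=0$. The coefficient of $a^4$ is not divisible by $(1-z^2)^2$, so there are infinitely many surfaces with $\delta=2$.

We have counted with the parity of the Morse index, as in \cite{W1}. Fine defines his signs by trivializing a determinant line, and we have not compared the two conventions. We also do not know whether Corollary 6.3 holds for knots which are not regular, since genus can be lost in a limit.

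Finally, it would be interesting to describe the varifold limits of the surfaces in Corollary 6.3 as the genus tends to infinity. We expect that they are singular along arcs where four sheets meet, and that the handles line up along these arcs as in Scherk's surface.

\end{document}
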